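\documentclass{article}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}{Fact}
\newtheorem{question}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tr}{\mathscr{T}}
\newcommand{\wh}{\widehat}
\newenvironment{pf}{\par\noindent{\it Proof:}\ }{\qquad$\diamond$\par\medskip}

\title{Combings of the R. Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the R. Thompson groups $F$ and $T$ are combable: each has a synchronously bounded combing by uniform quasi-geodesics. The combing sweeps through a tree pair, and we control it by tracking the nodes which are carried rigidly along the way. Consequently, a combable group can have infinite asymptotic dimension, fail the Tits alternative, and contain $\Z\wr\Z$, $\Q$, or an infinite torsion group. We also give a short argument, based on centralizers, which shows that $V$ is not semihyperbolic.
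\end{abstract}

\section{Introduction}

The purpose of this paper is to construct combings of the R. Thompson groups $F$ and $T$. The combing paths are uniform quasi-geodesics, and paths to neighbouring elements fellow travel synchronously. It follows that several finiteness properties familiar from non-positive curvature fail for combable groups. In the last section we show, by an independent argument, that $V$ is not semihyperbolic.

Combable groups were introduced in \cite{ECHLPT}. They have the geometry of an automatic group, with no condition on the language of the paths. They are of type $F_\infty$ and satisfy a quadratic isoperimetric inequality \cite{ECHLPT,Alonso}, and Bridson \cite{Bridson} showed that they need not be automatic. Guba and Sapir \cite{GS} asked whether $F$ is automatic. The geometric part of that question is whether $F$ is combable, and as far as we know this has been open for both $F$ and $T$.

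The two necessary conditions above were known. Both groups are of type $F_\infty$, by Brown and Geoghegan \cite{BG} and Brown \cite{Brown}, and both have quadratic Dehn function, by Guba \cite{Guba} and Migliorini \cite{Migliorini}. Weaker kinds of combing have also been studied. Cleary, Hermiller, Stein and Taback \cite{CHST} give a tame combing of $F$, and Funar and Kapoudjian \cite{FK} give an asynchronous combing of $T$. In the other direction, Hauze \cite{Hauze} shows that normal forms for $F$ which are geodesic up to an additive constant, in the standard generators, cannot be part of an automatic structure.

Our bookkeeping resembles the method used by Bleak, Bowman, Gordon Lynch, Graham, Hughes, Matucci and Sapir \cite{BBG} to describe centralizers in $V_n$. They follow those nodes of the infinite tree which an element carries rigidly, so that the rest of its action is confined to finitely many complementary carets. Since a generator changes the depth of such a node by a bounded amount, they also find that cyclic subgroups are undistorted. We track nodes along arbitrary paths, in place of the powers of one element. The result on $V$ uses the symmetric groups which, in their structure theorem, permute isomorphic components of a flow graph.

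Several other ideas are borrowed. The metric we use comes from Farley's cube complex \cite{Farley}, and our sweep is essentially a leftmost derivation of a diagram, as in \cite{GS}. Section \ref{systems} constructs, in the language of computer science, a double-ended queue with bounded update cost whose shape does not depend on its history. The recursion there is modelled on the recursive slowdown of Kaplan and Tarjan \cite{KT}; see \cite{ST} for history-independent trees. The count in Section \ref{Vsection} is in the spirit of Wilber's lower bound for search trees \cite{Wilber}.

Section \ref{basics} fixes notation. Sections \ref{systems} and \ref{stacks} concern only binary trees, and a reader willing to grant Propositions \ref{deque} and \ref{stack} can go directly to Section \ref{Fsection}.

\subsection{Statement of the results}

A \emph{path} of length $\ell$ is a sequence $\gamma(0),\ldots,\gamma(\ell)$, which we extend by $\gamma(t)=\gamma(\ell)$ for $t>\ell$. Let $G$ be a finitely generated group with word metric $d_G$. It is \emph{combable} if there are a constant $K$ and, for each $g\in G$, a path $\gamma_g$ from $1$ to $g$, of some length $\ell(g)$, such that
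\[
\frac{t-s}{K}-K\le d_G(\gamma_g(s),\gamma_g(t))\le K(t-s)\qquad (0\le s\le t\le \ell(g)),
\]
and such that $d_G(\gamma_g(t),\gamma_{ga}(t))\le K$ for every generator $a$ and every $t$. Some authors omit the quasi-geodesic condition; we use the stronger definition.

Here is our main result.

\begin{theorem}\label{main}
The R. Thompson groups $F$ and $T$ are combable.
\end{theorem}

In a group acting properly and cocompactly on a CAT(0) space, solvable subgroups are finitely generated and virtually abelian, and finite subgroups fall into finitely many conjugacy classes \cite{BH}. The next corollary shows how far combable groups can be from this. We know of no earlier combable group with any of the properties listed after the colons. We write $\overline T$ for the group of all lifts of elements of $T$ to the real line.

\begin{corollary}\label{consequences}
\begin{enumerate}
\item The group $F$ is torsion-free and combable, yet: it contains $\Z\wr\Z$, has infinite cohomological and asymptotic dimension, and fails the Tits alternative.
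\item The group $T$ is combable, yet: it has an infinite torsion subgroup and infinitely many conjugacy classes of finite subgroups.
\item The group $\overline T$ is combable, yet: it contains $\Q$.
\end{enumerate}
\end{corollary}

A group is \emph{semihyperbolic} \cite{AB} if it has a combing which also satisfies $d_G(a\gamma_g(t),\gamma_{ag}(t))\le K$ for every generator $a$. We do not obtain this extra condition, and our construction does not extend to $V$. So two questions are left.

\begin{question}
Is $F$ semihyperbolic? Is $T$?
\end{question}

\begin{question}
Is $V$ combable?
\end{question}

In a semihyperbolic group, centralizers of elements are finitely generated and cyclic subgroups are undistorted \cite{AB}. Both statements are proved for $V$ in \cite{BBG}, so one might expect $V$ to be semihyperbolic. Our last section rules this out.

\begin{theorem}\label{Vtheorem}
The R. Thompson group $V$ is not semihyperbolic.
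\end{theorem}

\subsection{Outline of the method}

To travel from $1$ to $g\in F$, we read a tree pair for $g$ from left to right, taking the domain tree apart and putting the range tree together. At any moment, the finished parts of the range tree form a stack of subtrees. To have an element of $F$ at that moment, we must bracket the stack into one tree.

The passage of time changes the right end of the stack, and multiplying $g$ by a generator changes its left end. We therefore need bracketings which can be edited at both ends at bounded cost. Section \ref{systems} provides these when the entries are numbered by consecutive integers and keep their numbers under editing. Our stacks have no such numbering, as a change at the left end shifts every position. In Section \ref{stacks} we measure positions from local maxima of the height of the stack, and interpolate between boundedly many such choices.

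\section{Charts, nodes, and distance\label{basics}}

We refer to \cite{CFP} for the groups $F<T<V$, their tree pairs, and the standard generators $x_0,x_1$ of $F$. Maps act on the right.

\subsection{Charts and bracketings}

A \emph{dyadic map} is an increasing piecewise linear homeomorphism between compact intervals with dyadic endpoints, which has finitely many breakpoints, all dyadic, and whose slopes are powers of $2$. A \emph{chart} is a dyadic map onto $[0,1]$. Thus $F$ is the set of charts on $[0,1]$. We also allow an \emph{empty chart} $\varnothing$ on a degenerate interval.

If $\varphi$ is a chart on $[x,y]$ and $\psi$ is a chart on $[y,z]$, their \emph{join} $\varphi\wedge\psi$ is the chart on $[x,z]$ which equals $\varphi/2$ on $[x,y]$ and $(1+\psi)/2$ on $[y,z]$. Joining with $\varnothing$ has no effect. A \emph{bracketing} of charts $\varphi_1,\ldots,\varphi_m$ on consecutive intervals is a chart built from them by $m-1$ joins. We write $\varphi_1\wedge\cdots\wedge\varphi_m$ for the bracketing from the left.

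Every non-empty chart is, in exactly one way, the join of two non-empty charts, its \emph{children}. The \emph{nodes} of $\varphi$ are $\varphi$ and its descendants. They form an infinite rooted binary tree $\tr(\varphi)$. Note that a node is itself a chart, so different charts can share nodes. The nodes of $1\in F$ are called \emph{standard}. We identify a standard node with its domain, a standard dyadic interval, and with its name in $\{0,1\}^*$.

For $i\in\Z$, let $e_i$ be the chart on $[i,i+1]$ given by translation. Let $\beta$ be a chart on $[i,j]$, and let $\varphi_i,\ldots,\varphi_{j-1}$ be non-empty charts on consecutive intervals. We set
\[
\beta[\varphi_i,\ldots,\varphi_{j-1}]=\theta\beta,
\]
where $\theta$ is the dyadic map with $\theta e_k=\varphi_k$ for each $k$. If $\beta$ is a bracketing of the $e_k$, this is the same bracketing of the $\varphi_k$.

\subsection{Counting nodes}

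For charts $\varphi$ and $\psi$ with the same domain, put
\[
d(\varphi,\psi)=|\tr(\varphi)\setminus\tr(\psi)|.
\]

\begin{lemma}\label{metric}
\begin{enumerate}
\item The number $d(\varphi,\psi)$ is the number of carets in either tree of the reduced tree pair for $\varphi^{-1}\psi$. The function $d$ is a metric, and is preserved by precomposition with dyadic maps.
\item The charts $\varphi$ and $\psi$ are bracketings of the same $d(\varphi,\psi)+1$ charts, namely their maximal common nodes.
\item Suppose $\varphi_k$ and $\psi_k$ have the same domain for each $k$. Any bracketing of $\varphi_1,\ldots,\varphi_m$ is within $m-1+\sum_k d(\varphi_k,\psi_k)$ of any bracketing of $\psi_1,\ldots,\psi_m$.
\end{enumerate}
\end{lemma}

\begin{pf}
The node of $\varphi$ named $w$ is a node of $\psi$ exactly when $\varphi^{-1}\psi$ carries the standard interval $w$ affinely onto a standard interval. This happens exactly when $w$ lies at or below a leaf of the reduced domain tree. The first two points follow, the triangle inequality being true of set differences in general. For the third, a node of the first bracketing is either one of the at most $m-1$ joins or a node of some $\varphi_k$.
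\end{pf}

In particular, the charts on any fixed non-degenerate interval form an isometric copy of $(F,d)$. We use two results from the literature.

\begin{fact}[\cite{Burillo,BCST}]\label{carets}
In each of $F$ and $T$, the word length of an element and the number of carets in its reduced tree pair are bounded by constant multiples of each other.
\end{fact}

\begin{fact}[\cite{Guba}]\label{dehn}
The finitely presented group $F$ has quadratic Dehn function.
\end{fact}

By Fact \ref{carets} we may prove Theorem \ref{main} with $d$ in place of the word metric. From now on, \emph{bounded} means bounded by an absolute constant, and $\varphi\approx\psi$ means that $d(\varphi,\psi)$ is bounded. The third point of Lemma \ref{metric} lets us rebracket boundedly many charts, and move each a bounded distance, at bounded cost. We do this without further comment.

\subsection{Paths and homotopies}

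The \emph{steps} of a path are the distances between consecutive terms. Two paths $\gamma,\gamma'$ are \emph{close} if their lengths differ by a bounded amount and $\gamma(t)\approx\gamma'(t)$ for all $t$. For paths with bounded steps, closeness is preserved by concatenation.

\begin{lemma}\label{homotopy}
There is an integer $K_0\ge4$ with the following property. Let $\sigma,\sigma'$ be paths in $F$ with the same endpoints, with steps at most $4$, and of length at most $L$, where $L\ge1$. Then there are paths $\sigma_0,\sigma_1,\ldots$ with these endpoints, of length at most $K_0L^2$ and with steps at most $K_0$, such that $\sigma_0=\sigma$, $\sigma_u=\sigma'$ for $u\ge K_0L^2$, and $d(\sigma_u(v),\sigma_{u+1}(v))\le K_0$ for all $u,v$.
\end{lemma}

\begin{pf}
Fix a finite presentation of $F$ on the generators $\{g: d(1,g)\le4\}$. The two paths are spelled by words $w,w'$ with the same value. By Fact \ref{dehn}, $ww'^{-1}$ bounds a van Kampen diagram with $O(L^2)$ faces and edges. Pass from $w$ to $ww'^{-1}w'$ by inserting inverse pairs, and then collapse the diagram to its base point one face or edge at a time. This gives a sequence of $O(L^2)$ words from $w$ to $w'$. Each comes from the one before by replacing a subword of bounded length with another of bounded length and the same value. So all the words have length $O(L^2)$, and consecutive words spell close paths.
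\end{pf}

\section{Bracketings with two free ends\label{systems}}

An \emph{$E$-system} on an interval of integers is a choice of a chart $D(i,j)$ on $[i,j]$, for all $i\le j$ in the interval, such that
\[
d\big(D(i-1,j),\,e_{i-1}\wedge D(i,j)\big)\le E,\qquad
d\big(D(i,j+1),\,D(i,j)\wedge e_j\big)\le E
\]
whenever these are defined. The aim of this section is the following result.

\begin{proposition}\label{deque}
For some $E$ there is an $E$-system $D$ on $\Z$ in which every $D(i,j)$ is a bracketing of $e_i,\ldots,e_{j-1}$.
\end{proposition}

\subsection{Working with blocks}

Fix $b\ge2$ and $n\ge1$. For $0\le i\le j\le bn$ write $I=\lceil i/b\rceil$ and $J=\lfloor j/b\rfloor$. A \emph{$K$-core} assigns to each such pair with $I\le J$ a chart $M(i,j)$ on $[I,J]$, in such a way that, whenever they are defined,
\begin{itemize}
\item $M(i-1,j)$ is within $K$ of $e_{I-1}\wedge M(i,j)$ if $b$ divides $i-1$, and within $K$ of $M(i,j)$ otherwise;
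\item $M(i,j+1)$ is within $K$ of $M(i,j)\wedge e_J$ if $b$ divides $j+1$, and within $K$ of $M(i,j)$ otherwise.
\end{itemize}

\begin{lemma}\label{blocks}
An $E_0$-system on $[0,b]$ and a $K$-core give an $(E_0+K+6)$-system on $[0,bn]$.
\end{lemma}

\begin{pf}
Translate the given system to every block $[kb,(k+1)b]$, and call all of these systems $D_0$. Put $\bar e_k=D_0(kb,(k+1)b)$ and $\overline M(i,j)=M(i,j)[\bar e_I,\ldots,\bar e_{J-1}]$. If $I>J$, then $i$ and $j$ are interior to one block, and we set $D(i,j)=D_0(i,j)$. Otherwise we set
\[
D(i,j)=D_0(i,Ib)\wedge\overline M(i,j)\wedge D_0(Jb,j).
\]
We compare $D(i-1,j)$ with $e_{i-1}\wedge D(i,j)$; the other end is symmetric.

If $I>J$, then $D(i-1,j)=D_0(i-1,j)$, even when $i-1=Jb$, and the distance is at most $E_0$.

Suppose $I\le J$ and $b$ does not divide $i-1$. In $D(i-1,j)$, replace the first two factors by $e_{i-1}\wedge D_0(i,Ib)$ and $\overline M(i,j)$. This costs at most $E_0+K+2$. Rebracketing the resulting four charts costs at most $3$.

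Suppose finally that $I\le J$ and $i-1=(I-1)b$. Replace $\overline M(i-1,j)$ by $\bar e_{I-1}\wedge\overline M(i,j)$, then replace $\bar e_{I-1}$ by $e_{i-1}\wedge D_0(i,Ib)$, and then rebracket. The three costs are at most $K+1$, $E_0+2$ and $3$.
\end{pf}

\begin{corollary}\label{logsystem}
There is a $6k$-system on $[0,2^k]$ for each $k\ge0$.
\end{corollary}

\begin{pf}
The unique bracketings form $0$-systems on $[0,1]$ and $[0,2]$. If $D_1$ is an $E$-system on $[0,n]$, then $M(i,j)=D_1(I,J)$ is an $E$-core. Apply Lemma \ref{blocks} repeatedly with $b=2$.
\end{pf}

\subsection{Slowing the core down}

When the blocks are long, each change in the core can be spread over many steps. The point of the next lemma is that the resulting constant $K_0$ does not depend on $E$.

\begin{lemma}\label{slow}
There is a constant $C$ such that, if $E\ge1$, $b\ge CE^2$, and there is an $E$-system on $[0,n]$, then there is a $K_0$-core for $b$ and $n$.
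\end{lemma}

\begin{pf}
Let $D_1$ be the system. The generators $x_0,x_1$ have at most three carets. So, by Fact \ref{carets}, there is a positive integer $L=O(E)$ such that for all $I<J$ we can choose paths of length $L$, with steps at most $3$, as follows:
\begin{align*}
P_{I,J}&\ \text{ runs from }\ D_1(I,J-1)\wedge e_{J-1}\ \text{ to }\ D_1(I,J),\\
Q_{I,J}&\ \text{ runs from }\ e_I\wedge D_1(I+1,J)\ \text{ to }\ D_1(I,J).
\end{align*}
Let $P_{I,I}$ and $Q_{I,I}$ be constantly $\varnothing$.

The pairs $(i,j)$ with given $I\le J$ have coordinates $u=Ib-i$ and $v=j-Jb$ in $\{0,\ldots,b-1\}$. We define $M(i,j)=M_{I,J}(u,v)$ one square at a time. Put $M_{I,I}=\varnothing$. For $I<J$, consider the paths
\[
P'(v)=e_I\wedge P_{I+1,J}(v),\qquad Q'(u)=Q_{I,J-1}(u)\wedge e_{J-1}.
\]
Their steps are at most $4$, and
\[
d(P'(0),Q'(0))\le2,\qquad P'(L)=Q_{I,J}(0),\qquad Q'(L)=P_{I,J}(0).
\]
For $u\le L$, let $v\mapsto M_{I,J}(u,v)$ be the path
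\[
Q'(u),\ldots,Q'(0),\ P'(0),\ldots,P'(L),\ Q_{I,J}(1),\ldots,Q_{I,J}(u).
\]
For consecutive values of $u$ these paths are at distance at most $4$ at all times. For $u=L$ the path has length $3L+1$ and has the same endpoints as $P_{I,J}$. For $u\ge L$ we use Lemma \ref{homotopy} to deform it into $P_{I,J}$.

Suppose $b-1\ge L+K_0(3L+1)^2$, which holds for a suitable $C$. Then adjacent points of the square have images within $K_0$ of each other, and on its sides we have
\begin{align*}
M_{I,J}(b-1,v)&=P_{I,J}(v),& d\big(M_{I,J}(0,v),\,e_I\wedge P_{I+1,J}(v)\big)&\le4,\\
M_{I,J}(u,b-1)&=Q_{I,J}(u),& M_{I,J}(u,0)=Q_{I,J-1}(u)\wedge e_{J-1}.&
\end{align*}
These are the conditions required for passing from one square to the next.
\end{pf}

\noindent{\it Proof of Proposition \ref{deque}:}
Choose $k$ so large that $b=2^k$ and $E=6k+K_0+6$ satisfy $b\ge CE^2$. Given an $E$-system on $[0,n]$, Lemma \ref{slow} supplies a $K_0$-core. Corollary \ref{logsystem} and Lemma \ref{blocks} then supply an $E$-system on $[0,bn]$, with the same $E$. Starting from $n=1$, we obtain $E$-systems on arbitrarily long intervals.

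Next we replace charts by bracketings. Mark the points $i+\frac13$, $i\in\Z$. For a chart $\varphi$, put $\pi(\varphi)=\varnothing$ if its domain contains no marked point, and $\pi(\varphi)=e_i$ if it contains only $i+\frac13$. Otherwise let $\pi(\varphi)$ be the join of the images of the two children of $\varphi$. The recursion stops because deep nodes have short domains. If $\varphi$ has domain $[i,j]$, then $\pi(\varphi)$ is a bracketing of $e_i,\ldots,e_{j-1}$.

We always have $\pi(\varphi\wedge\psi)=\pi(\varphi)\wedge\pi(\psi)$. Also, each join occurring in $\pi(\varphi)$ is $\pi(\nu)$ for some node $\nu$ of $\varphi$, and if $\nu$ is a node of $\psi$ then $\pi(\nu)$ is a node of $\pi(\psi)$. So $\pi$ does not increase distances, and it takes $E$-systems to $E$-systems.

Finally, translate our systems so that their intervals exhaust $\Z$. There are finitely many bracketings for each pair $i\le j$, so a diagonal argument gives a system on $\Z$.\qquad$\diamond$

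\medskip
We fix such a system $D$ for the rest of the paper.

\section{Bracketing a stack\label{stacks}}

A \emph{height function} is a map $h$ from a finite interval of integers to $\N=\{0,1,\ldots\}$ which changes by at most $1$ at each step.

\begin{proposition}\label{stack}
For every height function $h$ and time $t$ one can choose a bracketing $S(h,t)$ of $e_0,\ldots,e_{h(t)-1}$, invariantly under translation of time, so that the following hold.
\begin{enumerate}
\item If $h(t)>0$, then $e_{h(t)-1}$ has boundedly many ancestors in $S(h,t)$.
\item Let $|t-t'|=1$. If $h(t')=h(t)$ then $S(h,t')\approx S(h,t)$. If $h(t')=h(t)+1$ then $S(h,t')\approx S(h,t)\wedge e_{h(t)}$.
\item Let $p\in\{0,1\}$. Suppose $h\ge p$ on $[a,b]$ and $h(a),h(b)\le2$, and let $h'$ be the restriction of $h-p$ to $[a,b]$. Then for $t\in[a,b]$,
\[
S(h,t)\approx\begin{cases} S(h',t)&\text{if }p=0,\\ e_0\wedge S(h',t)[e_1,\ldots,e_{h(t)-1}]&\text{if }p=1.\end{cases}
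\]
\end{enumerate}
\end{proposition}

\subsection{Peaks and their weights}

A \emph{scale} is a power of two $s\ge4$. Say that a time $u$ \emph{beats} $u'$ if $h(u)>h(u')$, or if $h(u)=h(u')$ and $u<u'$. An \emph{$s$-peak} is a time which beats all other times within distance $s$ of it. Distinct $s$-peaks are more than $s$ apart.

Let $\tau$ be an $s$-peak and $t$ a time. Let $m$ be the minimum of $h$ on the closed interval between $\tau$ and $t$. Let $r$ be the largest distance from $t$ to an $s$-peak of that interval other than $\tau$, with $r=0$ if there is none. The \emph{weight} of $(s,\tau)$ at $t$ is
\[
w_{s,\tau}(t)=\max\big\{0,\ \min\{m-2s,\ 16s-h(t),\ s-r\}\big\}.
\]
If $\tau$ is not an $s$-peak, we give $(s,\tau)$ weight $0$.

\begin{lemma}\label{weights}
\begin{enumerate}
\item At most $12$ weights are positive at any time.
\item If $h(t)\ge16$, the weights at $t$ have sum at least $h(t)/8$.
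\item Each weight changes by at most $1$ when $t$ changes by $1$.
\item For $h$, $h'$ and $t$ as in the third point of Proposition \ref{stack}, the weights of $(s,\tau)$ at $t$ for $h$ and for $h'$ differ by at most $1$. Both vanish unless $\tau\in[a,b]$.
\end{enumerate}
\end{lemma}

\begin{pf}
A positive weight requires $2s<h(t)<16s$, which leaves at most three scales. It also requires $r<s$, which leaves at most two $s$-peaks on each side of $t$. This proves the first point.

For the second, take the scale with $4s\le h(t)<8s$. Start at $t$, and as long as possible move to a time within distance $s$ which beats the current one. We stop at an $s$-peak. Every time between $t$ and this peak is within $s$ of a time we visited, so $h\ge h(t)-s\ge3s$ on that interval. The $s$-peak of that interval nearest to $t$ has $m\ge3s$ and $r=0$, and hence has weight $s>h(t)/8$.

The third point holds because each of $m$, $h(t)$ and $r$ changes by at most $1$.

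For the last, suppose one of the two weights is positive. Then $h>2s$ between $\tau$ and $t$, so $h>s\ge4$ on the $s$-neighbourhood of that interval. This neighbourhood contains $t$ but neither $a$ nor $b$, so it lies in $[a,b]$. Therefore $h$ and $h'$ have the same $s$-peaks from $\tau$ to $t$ inclusive. The number $r$ is thus the same for both, while $m$ and the height at $t$ change by $p$.
\end{pf}

\subsection{Sharing the stack between peaks}

\noindent{\it Proof of Proposition \ref{stack}:}
If $h(t)<16$, let $S(h,t)=e_0\wedge\cdots\wedge e_{h(t)-1}$. Otherwise, list the pairs of positive weight at $t$ in lexicographic order, as $(s_1,\tau_1),\ldots,(s_q,\tau_q)$. Let $W_k$ be the sum of the first $k$ weights, and define cut points
\[
y_k=\left\lfloor h(t)\,\frac{W_k}{W_q}\right\rfloor\qquad(0\le k\le q).
\]
Each time $\tau$ gives a translate of the system $D$, namely
\[
D_\tau(i,j)=D\big(i-h(\tau),\,j-h(\tau)\big)[e_i,\ldots,e_{j-1}].
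\]
We set
\[
S(h,t)=D_{\tau_1}(y_0,y_1)\wedge\cdots\wedge D_{\tau_q}(y_{q-1},y_q).
\]
Adding pairs of weight $0$ to the list only adds empty factors.

Since $D(i,j)$ is within $E$ of $D(i,j-1)\wedge e_{j-1}$, the node $e_{j-1}$ has at most $E+1$ proper ancestors in $D(i,j)$. As $q\le12$, this gives the first point.

The other two points each compare two bracketings, and we treat them together. If either height is less than $16$, both sides are bracketings of at most $16$ charts and there is nothing to prove. Otherwise, use on both sides the list of all pairs which have positive weight on at least one side. It has at most $24$ terms. In the third point we renumber the entries for $h'$ by adding $p$. Since $h'(\tau)=h(\tau)-p$, each $D_\tau$ is then the same system on both sides.

By Lemma \ref{weights}, corresponding sums $W_k$ and $W'_k$ differ by at most $24$. Hence
\[
\left|\frac{W_k}{W_q}-\frac{W'_k}{W'_q}\right|\le\frac{48}{W_q}\le\frac{384}{h(t)}.
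\]
The two heights differ by at most $1$, so corresponding cut points $y_k$ and $y'_k$ differ by a bounded amount.

If $[y_{k-1},y_k]$ and $[y'_{k-1},y'_k]$ are disjoint, both have bounded length. If they meet in $[i,j]$, then by Proposition \ref{deque} the $k$th factor on either side is a bounded distance from $D_{\tau_k}(i,j)$ with boundedly many charts $e_l$ joined to its ends. So both sides of the required estimate are a bounded distance from bracketings of one and the same bounded list of charts. That list consists of these charts $D_{\tau_k}(i,j)$ and the $e_l$ which they do not cover.\qquad$\diamond$

\section{A combing of $F$\label{Fsection}}

\subsection{Tails and sweeps}

For a dyadic $x\in[0,1)$, let $\mu_x$ be the largest standard interval which begins at $x$ and does not contain $1$. If $\lambda=[x,y]$ is standard and $y<1$, put $\lambda^+=\mu_y$. The sequence $\lambda,\lambda^+,\lambda^{++},\ldots$ eventually runs through the intervals named $1^k0,1^{k+1}0,\ldots$. So there is a chart $\wh\lambda$ on $[x,1]$ which takes its terms affinely onto the intervals named $0,10,110,\ldots$. We call the charts $\wh\lambda$ \emph{tails}. They satisfy
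\begin{equation}\label{tails}
\wh\lambda=\lambda\wedge\wh{\lambda^+},\qquad
\wh{\lambda0}=\lambda0\wedge\big(\lambda1\wedge\wh{\lambda^+}\big).
\end{equation}
Put $\rho_x=\wh{\mu_x}$ for $x<1$, and $\rho_1=\varnothing$. Note that $\rho_0$ is the identity of $F$, and that each standard node containing $1$ is a tail.

A chart is \emph{plain} if it is standard or a tail. Children of plain charts are plain. A chart on a subinterval of $[0,1]$ has only finitely many nodes which are not plain, and we call its maximal plain nodes its \emph{leaves}.

A \emph{configuration} $(\nu_1,\ldots,\nu_h;\eta)$ consists of a \emph{stack} of non-empty charts $\nu_k$, followed by a chart $\eta$ which is a tail or is empty. The domains are required to be consecutive intervals ending at $1$. For each non-empty chart $\nu$ on $[x,y]\subseteq[0,1]$ we define a sequence of configurations from $(\,;\rho_x)$ to $(\nu;\rho_y)$, the \emph{sweep} of $\nu$.

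\begin{itemize}
\item Suppose $\nu$ is plain. Then $\nu=\lambda$ if $y<1$, and $\nu=\wh\lambda$ if $y=1$, where $\lambda=\mu_x0^k$ for some $k\ge0$. The sweep is
\[
(\,;\wh{\mu_x}),\ (\,;\wh{\mu_x0}),\ \ldots,\ (\,;\wh\lambda),\ (\nu;\rho_y).
\]
The first $k$ moves are \emph{descents}, and the last is the \emph{shift} of $\nu$. In both cases $\wh\lambda=\nu\wedge\rho_y$.
\item Suppose $\nu$ is not plain, and has children $\nu_0,\nu_1$. Run the sweep of $\nu_0$. Continue with the sweep of $\nu_1$, placing $\nu_0$ at the front of every stack. Finally, pass from $(\nu_0,\nu_1;\rho_y)$ to $(\nu;\rho_y)$. This last move is the \emph{merge} which produces $\nu$.
\end{itemize}

Thus the leaves are shifted from left to right. Each node which is not plain is produced by exactly one merge, which comes after the shift of its last leaf and before any further shift or descent. The length of the stack is a height function $h_\nu$.

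We now turn configurations into charts. Put $\varphi^*=\varphi x_0$ if $\varphi$ is standard and does not contain $1$, and $\varphi^*=\varphi$ otherwise. Then $\varphi^*\approx\varphi$, and $\varphi^*$ is not plain unless its domain contains $1$. This small twist is needed only in Lemma \ref{quasigeodesic}. If $(\nu_1,\ldots,\nu_h;\eta)$ is the configuration at time $t$ in the sweep of $\nu$, set
\[
\gamma_\nu(t)=S(h_\nu,t)[\nu_1^*,\ldots,\nu_h^*]\wedge\eta.
\]
This is a path of charts on $[x,1]$ from $\rho_x$ to $\nu^*\wedge\rho_y$. In particular, for $g\in F$ it is a path in $F$ from $1$ to $g$.

\begin{lemma}\label{steps}
The paths $\gamma_\nu$ have bounded steps.
\end{lemma}

\begin{pf}
For a descent or a shift, this follows from (\ref{tails}) and the second point of Proposition \ref{stack}. Suppose the move from time $t$ to $t+1$ merges the last two entries $\varphi,\psi$, and write $S_t=S(h_\nu,t)$. Then
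\[
S_t[\ldots,\varphi^*,\psi^*]\approx S_{t+1}[\ldots,\varphi^*]\wedge\psi^*\approx S_{t+1}[\ldots,\varphi\wedge\psi].
\]
The first estimate is the second point of Proposition \ref{stack}. The other holds because, by the first point, $S_{t+1}$ is a bracketing of boundedly many charts, the last of which is its final entry.
\end{pf}

\subsection{Fellow travelling}

\begin{lemma}\label{recursion}
Let $\nu$ be any non-empty chart on a subinterval of $[0,1]$, with children $\nu_0,\nu_1$. Then $\gamma_\nu$ is close to the path which lists the terms of $\gamma_{\nu_0}$ and then the terms of $\nu_0\wedge\gamma_{\nu_1}$.
\end{lemma}

\begin{pf}
Suppose $\nu$ is not plain. During the sweep of $\nu_0$ the function $h_\nu$ equals $h_{\nu_0}$, and runs from $0$ to $1$. During the sweep of $\nu_1$ it is a translate in time of $h_{\nu_1}+1$, and runs from $1$ to $2$. Apply the third point of Proposition \ref{stack} to these two intervals, with $p=0$ and $p=1$ respectively. Only one move lies outside them.

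Suppose $\nu$ is plain, so that its sweep is $k$ descents and a shift. If $\nu=\lambda$, the children are $\lambda0$ and $\lambda1$, and their sweeps together consist of $k+1$ descents and two shifts. If $\nu=\wh\lambda$, the children are $\lambda$ and $\wh{\lambda^+}$, and their sweeps together consist of $k$ descents and two shifts. In both cases the two paths agree up to time $k$ and end boundedly soon afterwards.
\end{pf}

\begin{corollary}\label{fellow}
If $g,g'\in F$ and $g\approx g'$, then $\gamma_g$ and $\gamma_{g'}$ are close.
\end{corollary}

\begin{pf}
By Lemma \ref{metric}, $g$ and $g'$ are bracketings of the same charts $\nu_1,\ldots,\nu_m$, with $m$ bounded. Applying Lemma \ref{recursion} a total of $m-1$ times shows that $\gamma_g$ is close to the path which lists, for $k=1,\ldots,m$ in turn, the terms of
\[
\nu_1\wedge\cdots\wedge\nu_{k-1}\wedge\gamma_{\nu_k}.
\]
The same is true of $\gamma_{g'}$.
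\end{pf}

\subsection{The paths are quasi-geodesics}

\begin{lemma}\label{quasigeodesic}
There is a constant $C$ such that, for all $g\in F$ and all times $s\le t$ in the sweep of $g$,
\[
t-s\le 5\,d(\gamma_g(s),\gamma_g(t))+C.
\]
\end{lemma}

\begin{pf}
Write $\gamma=\gamma_g$ and $\delta=d(\gamma(s),\gamma(t))$. Let $n_1$, $n_2$ and $n_3$ be the numbers of merges, shifts and descents between the two times. A node of $\gamma(u)$ other than the root is a node of the tail, a node of a starred entry of the stack, or a \emph{bracket node}, by which we mean a bracketing of two or more starred entries. A bracket node is never standard, since its first starred entry is not.

\emph{Merges.} A node $\nu$ produced between the two times is a node of $\gamma(t)$. Suppose it is also a node of $\gamma(s)$, other than the root. It is not plain, so it is not a node of the tail. Its domain does not lie in that of an entry at time $s$, for then it would already have been produced. So it is a bracket node, and all of its leaves have been shifted by time $s$. As it has not yet been produced, its last leaf is the one shifted most recently. Hence $\nu$ is an ancestor of the last starred entry. By Proposition \ref{stack} there are boundedly many such nodes, so $n_1\le\delta+C'$ for a constant $C'$.

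\emph{Shifts.} Of the leaves shifted between the two times, at most $2n_1$ are no longer entries at time $t$, and at most one contains the point $1$. Let $\lambda$ be any other. Then $\lambda^*$ is a node of $\gamma(t)$ and is not plain. Its domain lies in that of the tail at time $s$, where all nodes of $\gamma(s)$ are plain. So $\lambda^*$ is not a node of $\gamma(s)$, and $n_2\le2n_1+1+\delta$.

\emph{Descents.} Say that the descent from $\wh\mu$ to $\wh{\mu0}$ \emph{opens} $\mu$. Different descents open different standard nodes, none of which contains $1$. Let $\mu$ be opened between the two times. By (\ref{tails}), every new node which the tail ever acquires contains $1$. Since $\mu$ is a node of the tail just before it is opened, it is therefore a node of $\gamma(s)$.

We claim that $\mu$ is not a node of $\gamma(t)$. It is neither the root nor a bracket node, and once it has left the tail it cannot return. Let $\lambda$ or $\wh\lambda$ be the leaf of $g$ towards which the descent was made, so that $\lambda=\mu0^k$ with $k\ge1$. Then $\mu$ is not a node of that leaf. Being plain, it is therefore not a node of $g$, and so not a node of an entry with $\varphi^*=\varphi$. Any other entry is a leaf not containing $1$. If its domain contained $\mu$, that leaf would be $\lambda$, which is too small. This proves the claim, and so $n_3\le\delta$.

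Adding the three bounds gives the lemma.
\end{pf}

Lemma \ref{steps}, Corollary \ref{fellow} and Lemma \ref{quasigeodesic} prove Theorem \ref{main} for $F$.

\section{A combing of $T$}

An element of $T$ is a chart on an interval of length one, taken up to integer translation of the domain. We take nodes up to integer translation as well. Lemma \ref{metric} then holds in $T$, with the same proof, provided that a list of charts covering the circle may be rotated cyclically before it is bracketed.

Let $n(g)$ be the number of nodes of $g\in T$ which have an integer in the interior of their domain. This number is finite, it vanishes exactly on $F$, and
\begin{equation}\label{nlip}
|n(g)-n(g')|\le d(g,g').
\end{equation}

\begin{lemma}\label{retract}
For each $g\in T$ there is a path $g_0,\ldots,g_n$ in $T$, with $n=n(g)$ and with bounded steps, such that $g_0\in F$, $g_n=g$, and $j\le n(g_j)\le j+2$. If $g\approx g'$, the corresponding paths are close.
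\end{lemma}

\begin{pf}
If $g\in F$, put $g_0=g$. Otherwise, represent $g$ by a chart with $0$ in the interior of its domain. The nodes with this property form a chain $\kappa_1,\ldots,\kappa_n=g$, each a child of the next. Put $\kappa_0=\varnothing$. Consider the children of these nodes which are not themselves in the chain. Number them outwards from $0$, as $\alpha_1,\ldots,\alpha_a$ on the left and $\beta_1,\ldots,\beta_b$ on the right. Then $\kappa_j$ is a bracketing of $\alpha_{a_j},\ldots,\alpha_1,\beta_1,\ldots,\beta_{b_j}$ for some $a_j,b_j$, where $a_0=b_0=0$. Reading round the circle, define
\[
g_j=\kappa_j\wedge D(b_j,b)[\beta_{b_j+1},\ldots,\beta_b]\wedge D(-a,-a_j)[\alpha_a,\ldots,\alpha_{a_j+1}].
\]
Then $g_0\in F$, $g_n=g$, and $j\le n(g_j)\le j+2$. Passing from $g_j$ to $g_{j-1}$ transfers one or both children of $\kappa_j$ to the ends of the other two factors. So the steps are bounded, by Proposition \ref{deque}.

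Now let $g\approx g'$ with $g\ne g'$. The members of the chain which are also nodes of $g'$ are $\kappa_1,\ldots,\kappa_k$, for some $k\ge0$. They are the first $k$ members of the chain for $g'$, and both $n(g)-k$ and $n(g')-k$ are bounded. It is therefore enough to prove that $g_j\approx g'_j$ for $j\le k$.

Let $\nu_1,\ldots,\nu_m$ be the maximal common nodes of $g$ and $g'$ other than $\kappa_k$. We list them round the circle from the right end of $\kappa_k$, or from $0$ if $k=0$. Their number is bounded. The nodes $\beta_i$ with $i>b_k$ and $\alpha_i$ with $i>a_k$ have parents which are not nodes of $g'$. So they are bracketings of consecutive parts of this list, and together they use all of it. Removing them from the ends of their factors by Proposition \ref{deque}, we get
\begin{multline*}
g_j\approx\kappa_j\wedge D(b_j,b_k)[\beta_{b_j+1},\ldots,\beta_{b_k}]\wedge\nu_1\wedge\cdots\wedge\nu_m\\
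\wedge D(-a_k,-a_j)[\alpha_{a_k},\ldots,\alpha_{a_j+1}].
\end{multline*}
This also holds when $g\in F$, where it reads $g\approx\nu_1\wedge\cdots\wedge\nu_m$. The right-hand side is the same for $g'$.
\end{pf}

\noindent{\it Proof of Theorem \ref{main} for $T$:}
To reach $g$, follow $\gamma_{g_0}$ and then $g_0,\ldots,g_n$. These paths have bounded steps. By Lemma \ref{retract} and Corollary \ref{fellow}, neighbouring elements have close paths.

The first part of the path is a quasi-geodesic by Lemma \ref{quasigeodesic}, and the second is one by (\ref{nlip}). It remains to consider a point $\gamma_{g_0}(s)$ and a point $g_j$, at distance $\delta$ say. By (\ref{nlip}) we have $j\le\delta$. Hence $d(\gamma_{g_0}(s),g_0)=O(\delta)$, and by Lemma \ref{quasigeodesic} the time from $\gamma_{g_0}(s)$ to $g_0$ is $O(\delta+1)$. So the time from $\gamma_{g_0}(s)$ to $g_j$ is $O(\delta+1)$ as well.\qquad$\diamond$

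\medskip
\noindent{\it Proof of Corollary \ref{consequences}:}
The element $x_0$ and a non-trivial element supported in a fundamental interval for $x_0$ generate $\Z\wr\Z$. So $F$ contains $\Z^n$ for all $n$, and both of its dimensions are infinite. It has no non-abelian free subgroup \cite{BS}, and it is not virtually solvable because its commutator subgroup is infinite and simple \cite{CFP}.

The dyadic rotations form an infinite torsion subgroup of $T$, with elements of unbounded order.

The central extension $\overline T$ of $T$ by $\Z$ is defined by the Euler cocycle, which is bounded. So $\overline T$ is quasi-isometric to $T\times\Z$ \cite{Gersten}. Combability is preserved by direct products and by quasi-isometries \cite{ECHLPT,AB}, so $\overline T$ is combable. It contains $\Q$ by a theorem of Belk, Hyde and Matucci \cite{BHM}.\qquad$\diamond$

\section{The group $V$ is not semihyperbolic\label{Vsection}}

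We now let $V$ act on the Cantor set $\{0,1\}^\omega$, and identify a finite word with the cone beneath it. The node of $g\in V$ named $w$ is the restriction of $g$ to the preimage of the cone $w$, followed by deletion of the prefix $w$. As before, $d(f,g)=|\tr(f)\setminus\tr(g)|$ counts the carets of $f^{-1}g$. It is a left-invariant metric, so it is at most a constant multiple of the word metric. A standard node is a node of $g$ exactly when $g$ carries it to a cone by a prefix replacement. The \emph{level} of a node is the depth of the smallest cone containing its domain.

We use an element whose flow graph has many isomorphic components. As in \cite[Theorem 1.1]{BBG}, its centralizer permutes them arbitrarily. A two-sided combing must then advance in all of the components at nearly the same rate, and we show that this takes too long.

\medskip
\noindent{\it Proof of Theorem \ref{Vtheorem}:}
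Suppose that $V$ is semihyperbolic. For $k,N\ge1$, let $\alpha\in F$ act as $x_0^N$ on each of the $2^k$ cones of depth $k$, and let $\gamma$ be the combing path to $\alpha$. The element $x_0^N$ has $N+1$ carets, so $\alpha$ has word length $O(N2^k)$ by Fact \ref{carets}.

For distinct cones $u,v$ of depth $j\le k$, let $\sigma_{uv}\in V$ exchange the prefixes $u$ and $v$. It commutes with $\alpha$. An element of $F$ with at most $2j$ carets carries $u$ and $v$ rigidly to cones of depth at most $4$, so $\sigma_{uv}$ has word length $O(j)$. Both $\gamma$ and $\sigma_{uv}\gamma$ therefore stay within $O(j)$ of the combing path to $\alpha\sigma_{uv}=\sigma_{uv}\alpha$. Thus there is an integer $K\ge1$, independent of $k$ and $N$, such that $\gamma$ has length at most $KN2^k$, has steps at most $K$, and satisfies
\begin{equation}\label{symmetry}
d(\gamma(t),\sigma_{uv}\gamma(t))\le Kj\quad\text{for all }t.
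\end{equation}
We take $N=4Kk$. A \emph{loss} is a pair $(t,\nu)$ such that $\nu$ is a node of $\gamma(t)$ but not of $\gamma(t+1)$. There are at most $K^2N2^k$ losses. We will bound their number from below, level by level.

\emph{Few nodes have small level.} We claim that, for $2\le i\le k$, at most $Ki2^i$ nodes of $\gamma(t)$ have level less than $i$. Let $u,v$ be distinct cones of depth $i$. Let $\nu$ be a common node of $\gamma(t)$ and $\sigma_{uv}\gamma(t)$, named $w$ in $\gamma(t)$. Then $\gamma(t)^{-1}\sigma_{uv}\gamma(t)$ is a prefix replacement on $w$. If the domain of $\nu$ meets the complement of $u\cup v$, this prefix replacement fixes a non-empty open set pointwise. It is then the identity, and the domain of $\nu$ misses $u\cup v$. By (\ref{symmetry}), therefore, at most $Ki$ nodes of $\gamma(t)$ meet both $u\cup v$ and its complement.

Order the cones of depth $i$ cyclically. A node of level less than $i$ meets some such cone $u$ without lying in it. For at least one of the two neighbours $v$ of $u$, it does not lie in $u\cup v$. There are $2^i$ pairs of neighbours, and the claim follows.

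\emph{All cones advance together.} Fix $1\le j\le k$. For a cone $u$ of depth $j$, let $n_u(t)$ count the standard nodes at or below $u$ which are not nodes of $\gamma(t)$. This number starts at $0$, changes by at most $K$ at each step, and ends at a value of at least $N2^{k-j}$. The standard node $uw$ is a node of $\sigma_{uv}\gamma(t)$ exactly when $vw$ is a node of $\gamma(t)$. So (\ref{symmetry}) gives $|n_u(t)-n_v(t)|\le Kj$.

Fix one cone $u_0$ of depth $j$, and let $t_q$ be the first time at which $n_{u_0}\ge4Kjq$. This defines at least
\[
\left\lfloor\frac{N2^{k-j}}{4Kj}\right\rfloor\ge\frac{N2^{k-j}}{8Kj}
\]
consecutive time intervals $[t_q,t_{q+1}]$. Across each of them, every $n_u$ increases by at least $4Kj-K-2Kj>0$.

\emph{Counting losses.} Suppose $2\le i<j\le k$ and $2^j\ge4Ki2^i$, and consider one of the intervals $[t_q,t_{q+1}]$. At or below each cone of depth $j$, choose a standard node which is a node of $\gamma(t_q)$ but not of $\gamma(t_{q+1})$. These $2^j$ nodes have disjoint domains. In the binary tree $\tr(\gamma(t_q))$ there are thus $2^j-1$ nodes which are least common ancestors of two of them. Each of these has level less than $j$. None is a node of $\gamma(t_{q+1})$, since each has a descendant which is not. By the claim, at least $2^j-1-2^{j-2}\ge2^{j-1}$ of them have level at least $i$. Summing over $q$, we find at least
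\[
\frac{N2^k}{16Kj}
\]
losses $(t,\nu)$ in which the level of $\nu$ lies in $[i,j)$.

Now put $j_1=2$ and $j_{m+1}=j_m+\lceil\log_2(4Kj_m)\rceil$, and take $k=j_M$. The ranges $[j_m,j_{m+1})$ are disjoint, so
\[
\sum_{m=2}^{M}\frac1{j_m}\le16K^3
\]
for every $M$. But $j_m=O(m\log m)$, so the series diverges. This contradiction proves the theorem.\qquad$\diamond$

\end{document}
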